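# Every scattered beam has a dense image in the spatial three-body problem with a light body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Newtonian three-body problem in $\mathbb R^d$, $d\ge3$, with positive masses satisfying $m_3\le10^{-4}\min(m_1,m_2)$. We prove that any two hyperbolic asymptotic velocities of equal energy are joined by a solution with no triple collision and at most finitely many regularized binary collisions. For every incoming velocity, the outgoing velocities of collision-free solutions contain an open set of full measure. This answers Montgomery's question "Does a scattered beam have a dense image?" for these masses. The proof rests on a converse to the Tanaka–Yu estimate that each binary collision costs at least $d-2$ units of Morse index.

## 1. Introduction

Let $E=\{q\in(\mathbb R^d)^3:\sum m_iq_i=0\}$, with the mass norm $\|q\|^2=\sum m_i|q_i|^2$. Newton's equations are
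$$\ddot q=\nabla U(q),\qquad U=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.$$
All positive energies are equivalent by scaling, so we fix the energy $1/2$, that is, $\|\dot q\|^2=1+2U$.

Let $S$ be the unit sphere of $E$ and $S^\circ$ its collision-free part. A solution is *bi-hyperbolic* if $\dot q(t)\to a_\pm\in S^\circ$ as $t\to\pm\infty$. The solutions with a given $a_-$ form a *beam*. Its *image* $\mathcal I(a_-)\subset S^\circ$ is the set of $a_+$ attained by its collision-free bi-hyperbolic solutions.

Maderna and Venturelli asked which pairs $(a_-,a_+)$ occur [MV1, Question 2]. Whether $\mathcal I(a_-)$ is dense, as it is for two bodies, is the fourth of Montgomery's *Four Open Questions for the N-Body Problem* [Mon]. Even the density of the set of related pairs for three bodies is listed as unknown in [MV3].

### Previous results

- Maderna and Venturelli [MV2] constructed hyperbolic motions with any initial configuration and any asymptotic velocity at *one* end.
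- Duignan, Moeckel, Montgomery and Yu [DMMY] proved that $\mathcal I(a_-)$ has nonempty interior for generic $a_-$. To my knowledge this is the best previous result for the full Newtonian problem.
- Moeckel [Moe] treated the regularized isosceles subproblem, whose shape space is an interval. Using Simó's numerical description of the collision manifold, he obtains essentially all of this interval or about half of it, depending on the masses.
- Lie and Yu [LY] connected all pairs in the planar $n$-body problem with strong-force potentials $r^{-\alpha}$, $\alpha\ge2$, where collisions have infinite action.

### New results

Binary collisions are regularized by the usual bounce, recalled in §2.

**Theorem A.** *Let $d\ge3$ and $0<m_3\le10^{-4}\min(m_1,m_2)$. For all $a_-,a_+\in S^\circ$ there is a regularized solution $q:\mathbb R\to E\setminus\{0\}$, with at most finitely many binary collisions, such that $\dot q(t)\to a_\pm$ as $t\to\pm\infty$.*

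**Theorem B.** *Under the same hypotheses, for every $a_-\in S^\circ$ the image $\mathcal I(a_-)$ contains an open subset of $S$ of full measure. In particular it is dense.*

The mass condition is independent of $a_\pm$ and of $m_1/m_2$. The light body may carry any fraction of the energy at either end. The constant $10^{-4}$ is not optimized. The planar problem, three comparable masses, and four or more bodies are not covered.

### Method

Following Tanaka [Ta], Yu [Yu] showed that each binary collision in a limit of critical points of a regularized Newtonian action contributes *at least* $d-2$ to the Morse index. See [HPW] for refinements. Yu also remarks that the limiting Kepler orbit has no negative directions in its own plane.

We prove the matching upper bound: a close binary encounter far from triple collision contributes *at most* $d-2$ (§3). Solutions far from triple collision follow point billiard trajectories [FKM], which have boundedly many collisions. Their index is therefore bounded (§4).

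We then construct a homology class of paths whose degree exceeds this bound, and whose paths are shorter than every path through triple collision (§5). Along these paths the light body shuttles between the other two. The resulting critical points (§6) cannot collapse, because of their length, and cannot escape to infinity, because of their index. This proves Theorem A (§7). A topological argument removes the binary collisions (§8).

Min-max methods with index estimates were applied to scattering by fixed centres in [BBD].

### Notation and quoted facts

For a chosen pair of bodies, let $x$ be their relative position and $X$ the vector from their centre of mass to the third body. Then $\|q\|^2=\mu|x|^2+\mu'|X|^2$ with the usual reduced masses. Put $P=\mu'\dot X$. For the pair $(1,2)$ set
$$\delta=10^{-4},\qquad \varepsilon=\sqrt{\mu'/\mu}\le\sqrt{2\delta}<0.01415,\qquad\theta=\arctan\varepsilon .$$

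Solutions are geodesics of the Jacobi metric $(1+2U)\|dq\|^2$. For a collision-free solution on a compact interval, $\operatorname{ind}q$ denotes the index of the form $\int(\|\dot\xi\|^2+\nabla^2U(q)[\xi,\xi])\,dt$ on smooth fields vanishing at the ends.

Besides standard Morse theory of geodesics [Mi, Du], we use the following facts.

**(F1)** [MV2, Theorem 1.1 and §1.3] The Jacobi distance extends to a continuous distance $\phi$ on $E$. For each $b\in S^\circ$ there is a $\phi$-minimizing ray $\gamma:[0,\infty)\to E$ with $\gamma(0)=0$ and $\gamma(t)/t\to b$. For $t>0$ it is a collision-free solution.

**(F2)** [Ch, DMMY] The initial conditions of motions that are hyperbolic in the future form an open set. On it the asymptotic velocity is analytic. Locally uniformly, all mutual distances are at least $ct$ for large $t$. The same holds in the past.

**(F3)** (Sundman; see [SM].) At a triple collision the normalized configuration approaches the set of central configurations. A regularized solution in $\mathbb R^3$ with nonzero angular momentum exists for all time and has no triple collision.

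We take $d\in\{3,5\}$ until the end of §8, where the other dimensions are deduced.

## 2. Regularization

We regularize all three sides of the triangle in the manner of Kustaanheimo–Stiefel and Heggie [KS, He]. Let $\mathbb F=\mathbb C$ if $d=3$ and $\mathbb F=\mathbb H$ if $d=5$. The Hopf map
$$\sigma:\mathbb F^2\to\mathbb R\oplus\mathbb F=\mathbb R^d,\qquad\sigma(a,b)=(|a|^2-|b|^2,\,2\bar ab)$$
satisfies $|\sigma(u)|=|u|^2$ and $d\sigma\,d\sigma^T=4|u|^2I$. Its fibres are the orbits of the unit scalars $S^{d-2}\subset\mathbb F$ acting on the left.

Put
$$M=\{(u_1,u_2,u_3)\in(\mathbb F^2)^3\setminus\{0\}:\ \sigma(u_1)+\sigma(u_2)+\sigma(u_3)=0\}.$$
Define $\Pi:M\to E\setminus\{0\}$ by letting the $\sigma(u_j)$ be the sides $x_1=q_3-q_2$, $x_2=q_1-q_3$, $x_3=q_2-q_1$. This is the quotient map by $G=G_1\times G_2\times G_3=(S^{d-2})^3$.

The equation of $M$ says that the $3\times2$ matrix with rows $u_j$ has orthogonal columns of equal length. Hence $M\cong(0,\infty)\times V$, where $V$ is the Stiefel manifold of orthonormal 2-frames in $\mathbb F^3$. Taking the second column gives a fibration
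$$S^{2d-3}\longrightarrow V\longrightarrow S^{3d-4}.\tag{2.1}$$

Let $J$ be the moment map of $G$ on $T^*M$. Over collision-free configurations, $J^{-1}(0)$ consists of the covectors $\Pi^*p$. There is a smooth, $G$-invariant, nonnegative, fibrewise quadratic function $K$ on $T^*M$ such that
$$K(\Pi^*p)=\|p\|^2/(1+2U)$$
over these configurations.

To construct $K$, note that near $u_j=0$ the manifold $M$ is a product of the variables $(u,X)$, $u=u_j$, with the other two factors of $G$. There we take
$$K=\frac{|p_u|^2/(4\mu)+|u|^2|P|^2/\mu'}{|u|^2(1+2U)}.\tag{2.2}$$
The denominator is analytic and positive. Elsewhere we use local trivializations of $\Pi$, and we patch with an invariant partition of unity.

The group $G$ acts freely on $\widetilde{\mathcal N}=\{J=0,K=1\}$, since $p_u\ne0$ when $u=0$. The quotient $\mathcal N$ is a hypersurface in a $4d$-dimensional reduced symplectic manifold. The Hamiltonian $K/2$ induces an analytic flow on $\mathcal N$. Its parameter $s$ is Jacobi arclength, and $dt=ds/(1+2U)$. Its orbits are the *regularized solutions*.

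The collision set $C_j=\{u_j=0\}\subset\mathcal N$ has codimension $d$, and the flow is nowhere tangent to it. It has coordinates
$$(X,P,\omega)\in(\mathbb R^d\setminus\{0\})\times\mathbb R^d\times S^{d-1},\qquad\omega=\sigma(p_u)/|p_u|^2 .$$
The symplectic form restricts to $dP\wedge dX$ on $C_j$.

Thus a collision is continued by keeping the energy, $X$, $P$ and $\omega=\lim x_j/|x_j|$. This rule defines regularized solutions in every dimension.

**Lemma 2.1.** *Suppose a regularized solution stays in a compact subset of $E\setminus\{0\}$ for $t\in[0,T)$, where $T<\infty$. Then its orbit stays in a compact subset of $\mathcal N$ and extends past $T$.*

*Proof.* Away from binary collisions the velocities are bounded by the energy relation. Near a binary collision the corresponding $\dot P$ is bounded. Hence $P$ stays bounded, and (2.2) bounds $p_u$.

On a compact subset of $\mathcal N$, the function $dt/ds$ vanishes only on the $C_j$, to which the flow is nowhere tangent. So bounded duration in $t$ implies bounded duration in $s$. ∎

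The identity $\frac{d^2}{dt^2}\|q\|^2=2+2U$ holds between collisions, and $\frac d{dt}\|q\|^2$ is continuous across them. So $\|q\|^2$ is strictly convex. If it has an interior minimum at $t=0$, then
$$\|q(t)\|^2\ge\|q(0)\|^2+t^2.\tag{2.3}$$

## 3. A binary encounter costs at most $d-2$

Let $x:[t_1,t_2]\to\mathbb R^d\setminus\{0\}$ be a smooth solution of
$$\ddot x=f+F(t),\qquad f=-\kappa x/r^3,\qquad r=|x|.$$
Put $v=\dot x$, $g=x\cdot v$ and $w=|v|^2-2\kappa/r$. Assume that, for some constant $C_0$,
$$|F|\le C_0\kappa r,\quad r\le C_0,\quad C_0^{-1}\le w\le C_0,\quad r(t_1),r(t_2)\ge C_0^{-1},\quad g(t_1)<0<g(t_2).\tag{3.1}$$
In this section $\kappa>0$ is small and all constants depend only on $C_0$. No lower bound on $\min r$ is assumed.

We have $\dot g=\frac12|v|^2+\frac12w+x\cdot F\ge\frac12|v|^2$, and $g$ is bounded. Hence $g$ has a single zero $t_0$, which is simple, and
$$\int_{t_1}^{t_2}(1+|v|^2)\,dt\le C.\tag{3.2}$$

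Write a vector field along $x$ as $\xi=\nu+\alpha v$ with $\nu\perp v$, and set $\varrho=|\nu|+|\alpha|$. Then $\varrho$ is comparable to $|\xi|$ at $t_1$ and $t_2$, and $\int|\xi|^2\le C\max\varrho^2$. Let $H=\nabla^2(\kappa/r)$.

**Lemma 3.1.** *If a smooth field $\xi$ satisfies the $d-2$ linear conditions $\xi(t_0)\in\operatorname{span}(x(t_0),v(t_0))$, then*
$$\int_{t_1}^{t_2}\big(|\dot\xi|^2+H\xi\cdot\xi\big)\,dt\ \ge\ c\,(\operatorname{osc}\varrho)^2-C\kappa\max\varrho^2,$$
*where $c>0$ and $\operatorname{osc}\varrho=\max\varrho-\min\varrho$.*

*Proof.* We write the integrand as a total derivative plus nonnegative terms. Put
$$k=\frac{\kappa}{r|v|^2}\in(0,\tfrac12),\qquad L=|x\wedge v|,\qquad W=x\wedge v\wedge\xi .$$
Let $P_\perp$ be the projection onto $\{x,v\}^\perp$. Then $w=(1-2k)|v|^2$, $\ g^2+L^2=r^2|v|^2$, and
$$|W|^2=L^2|P_\perp\nu|^2=L^2|\nu|^2-|v|^2(x\cdot\nu)^2.$$

For a function $\Phi(x,v,\xi)$, let $\Phi'$ be its time derivative computed as if $F=0$. Thus $\dot\Phi=\Phi'+\partial_v\Phi\cdot F$. Let $D\nu$ be the part of $\nu'$ orthogonal to $v$, and let $A=|v|\alpha'-2f\cdot\nu/|v|$.

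Expand the integrand using $\dot\xi=\nu'+\alpha'v+\alpha f$, $\ f'=Hv$ and $\nu'\cdot v=-f\cdot\nu$. This gives
$$|\dot\xi|^2+H\xi\cdot\xi=(2\alpha f\cdot\nu+\alpha^2f\cdot v)'+A^2+|D\nu|^2+H\nu\cdot\nu-\frac{3(f\cdot\nu)^2}{|v|^2}.$$
The last two terms together equal
$$-\frac{k|v|^2}{r^2}|\nu|^2+\frac{3k(1-k)}{r^4}\big(L^2|\nu|^2-|W|^2\big).$$

Now set
$$T=s_0I+s_1P_\perp,\qquad s_0=\frac{kg}{r^2},\qquad s_1=\frac{L^2}{2r^2g}.$$
We have $g'=(1-k)|v|^2$, $\ k'=-k(1-2k)g/r^2$, $\ L'=0$ and $P_\perp'=0$. Therefore
$$s_0'+s_0^2=-\frac{2k(1-k)|v|^2}{r^2}+\frac{3k(1-k)L^2}{r^4},$$
$$s_1'+2s_0s_1+s_1^2=-L^2\Big(\frac{5/4-k}{r^4}+\frac{w}{4r^2g^2}\Big).$$
Substituting $|D\nu|^2=|D\nu-T\nu|^2+(T\nu\cdot\nu)'-(T'+T^2)\nu\cdot\nu$, we obtain
$$|\dot\xi|^2+H\xi\cdot\xi=B'+\mathcal E,\tag{3.3}$$
where
$$B=\frac{2(f\cdot\xi)(v\cdot\xi)-(f\cdot v)|\xi|^2}{|v|^2}+\frac{|W|^2}{2r^2g},$$
$$\mathcal E=A^2+|D\nu-T\nu|^2+\frac{kw|\nu|^2}{r^2}+\frac{w|W|^2}{4r^2g^2}+\frac{(1-2k)(5-6k)|W|^2}{4r^4}.$$

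Every term of $\mathcal E$ is nonnegative. Since $L^2P_\perp$ is polynomial in $(x,v)$, the identity also holds where $L=0$. The hypothesis says that $W(t_0)=0$, so $W/g$ and $B$ are smooth through $t_0$.

Next we estimate the errors. From $|F|\le C_0\kappa r$ and $|f|r/|v|^2=k$ we get
$$|\partial_vB\cdot F|\le C\kappa\big(|\xi|^2+|W|^2/g^2\big)\le C\kappa\big(|\xi|^2+\mathcal E\big).$$
At the endpoints the first term of $B$ is $O(\kappa\varrho^2)$, and the second has the sign of $g$. Integrating (3.3) gives
$$\int\big(|\dot\xi|^2+H\xi\cdot\xi\big)\ge\tfrac12\int\mathcal E-C\kappa\max\varrho^2.\tag{3.4}$$

It remains to control the oscillation. We have
$$|\alpha'|\le\frac{|A|}{|v|}+\frac{2k|\nu|}r,\qquad|D\nu|\le|D\nu-T\nu|+\frac{k|v||\nu|}r+\frac{|v||W|}{2r|g|}.$$
The contributions of $F$ to $\dot\alpha$ and $\dot\nu$ are $O(\kappa\varrho)$. Hence $|\dot\varrho|\le C|v|\sqrt{\mathcal E}+C\kappa\varrho$ almost everywhere. By (3.2),
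$$\operatorname{osc}\varrho\le C\Big(\int\mathcal E\Big)^{1/2}+C\kappa\max\varrho .$$
Together with (3.4), this proves the lemma. ∎

## 4. Solutions far from triple collision

For each $b\in S^\circ$ fix a closed circular cone $\mathcal C(b)$ with axis $b$ whose nonzero points are collision-free. In this cone $\|\nabla^iU(q)\|\le C\|q\|^{-1-i}$ for $i=0,1,2$.

Let $q^n$ be regularized solutions such that $\|q^n\|$ has an interior minimum at $t=0$. Suppose there are times $T_n>0$ with
$$\|q^n(T_n)\|\to\infty,\qquad q^n(T_n)/\|q^n(T_n)\|\to b .$$
Let $t_n\ge0$ be the least time such that $q^n([t_n,T_n])\subset\mathcal C(b)$. We call $R_n=\|q^n(t_n)\|$ the *entry radius*. By (2.3), $t_n\le R_n$.

**Lemma 4.1.**

**(a)** *Suppose $R_n\le R_*$ for all $n$, where $R_*\ge1$. Then $T_n\to\infty$, the points $q^n(R_*)$ are bounded, and $\|\dot q^n(t)-b\|\le C/t+o(1)$ uniformly on $[R_*,T_n]$.*

**(b)** *Suppose $R_n\to\infty$, and continue the solutions maximally. Then a subsequence of $y^n(t)=q^n(R_nt)/R_n$ converges locally uniformly on $\mathbb R$ to a broken line $y$ with $\|y(t)\|^2=\varpi^2+t^2$, where $\varpi>0$. This broken line has at most $1+\pi/\theta$ collisions.*

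*Proof.* (a) In the cone the speed is bounded wherever $\|q\|\ge1$. So $\|q^n(t)\|\le R_*+Ct$ on $[t_n,T_n]$, and $T_n\to\infty$.

By (2.3), $\|\ddot q^n\|\le C/t^2$ on $[R_*,T_n]$. Hence $\|\dot q^n(t)-\dot q^n(T_n)\|\le C/t$ there, and $q^n(T_n)=T_n\dot q^n(T_n)+O(\log T_n)$. Since $\|\dot q^n(T_n)\|\to1$, it follows that $\dot q^n(T_n)\to b$.

(b) Put $\kappa=1/R_n$. Then $\ddot y^n=\kappa\nabla U(y^n)$ and $\|\dot y^n\|^2=1+2\kappa U(y^n)$. Pass to a subsequence along which $\tau_n=t_n/R_n$ converges and $(y^n,\dot y^n)(\tau_n)\to(y_0,v_0)$. These are unit vectors with $\langle y_0,v_0\rangle\ge0$.

*The initial line misses the origin.* If $t_n=0$ for infinitely many $n$, then $y_0\perp v_0$. Otherwise $y_0\in\partial\mathcal C(b)$. On $[\tau_n,T_n/R_n]$ we have $\|\ddot y^n\|\le C\kappa/\max(1,t)^2$, so $\dot y^n\to v_0$ uniformly there. The equality $v_0=y_0$ would then force $b=y_0$, which is false. In both cases the line through $y_0$ with velocity $v_0$ has distance $\varpi>0$ from the origin.

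*Passage through an encounter.* In either time direction, $y^n$ converges in $C^1$ to this line until the line meets a binary collision, say at time $t_*$. We describe the forward direction. In the Jacobi coordinates of the colliding pair, the line has $X(t_*)\ne0$ and $x=(t-t_*)v_*$ with $v_*\ne0$.

Fix a small $\eta>0$. On $[t_*-\eta,t_*+\eta]$, as long as $|x^n|\le2\eta|v_*|$ and $X^n$ stays near $X(t_*)$, we have
$$\ddot X^n=O(\kappa),\qquad\ddot x^n=-\kappa_*x^n/|x^n|^3+O(\kappa|x^n|).$$
Here $\kappa_*$ is $\kappa$ times the total mass of the pair. So $X^n\to X$ in $C^1$. In the notation of §3, with $\kappa_*$ in place of $\kappa$, conservation of energy gives $w\to|v_*|^2$. Also $L\to0$, since $L$ is initially $o(1)$ and the torque is $O(\kappa)$.

The identity $g^2=r^2w+2\kappa_*r-L^2$ now gives $|g|=|v_*|r+o(1)$, while $\dot g\ge w/2$. These relations persist through regularized collisions. Thus $r$ first decreases and then increases. For any fixed $\eta'>0$, it does so at speed $|v_*|+o(1)$ where $r\ge\eta'$, and it spends time $O(\eta')+o(1)$ in $\{r\le\eta'\}$.

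Consequently $r\to|v_*||t-t_*|$ uniformly, and the estimates hold on the whole interval. At $t_*+\eta$ a subsequence of the states converges. The limiting relative velocity is radial and outward, with length $|v_*|$. So the limit continues along a new line, and $\|\dot y\|$ and $\langle y,\dot y\rangle$ do not jump at $t_*$.

*Counting collisions.* It follows that $\|y\|^2=\varpi^2+(t-t')^2$ throughout, for a single $t'$. The curve $y/\|y\|$ has speed $\varpi/\|y\|^2$, so its total length is at most $\pi$. Consecutive collisions involve different pairs, because a line meets a subspace not containing it at most once.

Use the coordinates $(\sqrt\mu\,x,\sqrt{\mu'}X)$ of the pair $(1,2)$. The three collision subspaces have the form $\ell\otimes\mathbb R^d$. Here $\ell\subset\mathbb R^2$ is vertical, or has slope $-\varepsilon\lambda_0$ or $\varepsilon(1-\lambda_0)$, where $\lambda_0=m_2/(m_1+m_2)$. The angles between these lines are at least $\theta$.

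There are therefore at most $1+\pi/\theta$ collisions, and the construction reaches all of $\mathbb R$. Finally $t'=0$, since each $\|y^n\|$ is minimal at $0$. ∎

**Proposition 4.2.** *Let $q^n$ be collision-free solutions on $[T_n^-,T_n^+]$ such that $\|q^n\|$ has an interior minimum at $0$. Suppose the endpoints tend to infinity in directions $b_\pm\in S^\circ$. Suppose also that, for all $n$,*
$$\operatorname{ind}q^n>(d-2)(1+\pi/\theta)+2d .$$
*Then the entry radii $R_n^\pm$ at the two ends are bounded.*

*Proof.* Suppose not. After passing to a subsequence and possibly reversing time, we may assume that $R_n=R_n^+\ge R_n^-$ and $R_n\to\infty$. Apply Lemma 4.1(b). We may assume that the rescaled entry times $\tau_n^\pm\in[-1,1]$ converge to $\tau^\pm$. The configurations $y(\tau^\pm)$ are collision-free.

Surround the collision times of $y$ in $(\tau^-,\tau^+)$ by small disjoint intervals $I_1,\dots,I_m$, where $m\le1+\pi/\theta$. By the preceding proof, (3.1) holds on each $I_i$, uniformly for large $n$.

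Rescaling preserves the index, so consider
$$Q(\xi)=\int\big(\|\dot\xi\|^2+\kappa\nabla^2U(y^n)[\xi,\xi]\big)\,dt .$$
Outside the $I_i$ we have $\|\nabla^2U(y^n)\|\le C(1+|t|)^{-3}$. This follows from uniform convergence between the entry times, and from the cone bounds elsewhere. On $I_i$, in Jacobi components, the integrand is
$$\mu\big(|\dot\xi_x|^2+H\xi_x\cdot\xi_x\big)+\mu'|\dot\xi_X|^2+O(\kappa\|\xi\|^2).$$

Impose the condition $\xi(\tau_n^+)=0$, and impose the condition of Lemma 3.1 on $\xi_x$ in each $I_i$. These are at most $2d+(d-2)m$ linear conditions. Put
$$\mathcal J=\int_{\text{outside }\bigcup I_i}\|\dot\xi\|^2+\sum_i\Big(\int_{I_i}|\dot\xi_X|^2+(\operatorname{osc}_{I_i}\varrho)^2\Big).$$

Start at $\tau_n^+$ and cross the intervals one at a time, using that $\varrho$ is comparable to $|\xi_x|$ at their ends. We obtain $\varrho^2+|\xi_X|^2\le C\mathcal J$ on each $I_i$, and $\|\xi(t)\|^2\le C(1+|t|)\mathcal J$ elsewhere.

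Lemma 3.1 now gives $Q(\xi)\ge(c-C\kappa)\mathcal J\ge0$ for large $n$. Thus $\operatorname{ind}q^n\le2d+(d-2)m$, a contradiction. ∎

Fix an integer $N$ with $\pi/\theta+8<2N\le\pi/\theta+10$, and put $D=2N(d-2)$. Since $d\ge3$,
$$D-1>(d-2)(1+\pi/\theta)+2d.\tag{4.1}$$

## 5. A cycle of degree $D$ below the triple collision level

Fix $a_\pm\in S^\circ$ and put $b_\pm=\pm a_\pm$. Let $\gamma_\pm$ be the rays given by (F1) for $b_\pm$. For large $R$, let $z_\pm$ be the point of $\gamma_\pm$ of norm $R$.

Let $O=\Pi^{-1}(z_-)$. Let $\mathcal P$ be the space of $H^1$ paths in $M$ from $O$ to a point $u_+\in\Pi^{-1}(z_+)$.

**Proposition 5.1.** *There is $\ell_0>0$, independent of $R$, and a continuous family $(S^{2d-4})^N\to\mathcal P$ with the following properties.*

1. *The family represents a nonzero class in $H_D(\mathcal P;\mathbb Q)$.*
2. *Each path meets binary collisions at only finitely many times.*
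3. *The projection of each path to $E$ has Jacobi length less than*
$$A_R:=\phi(z_-,0)+\phi(0,z_+)-\ell_0/10 .$$

*Proof.* Use the Jacobi coordinates of the pair $(1,2)$. We follow the two rays and replace their parts near the origin.

**Cutting the rays.** Every central configuration satisfies $|q_3-\frac12(q_1+q_2)|\le\frac32|x|$. This is clear for the equilateral one, and when body 3 lies between the others. For the order $1,2,3$, the ratio $z=r_{23}/r_{12}$ solves Euler's equation
$$(m_1+m_2)z^5+(3m_1+2m_2)z^4+(3m_1+m_2)z^3=(m_2+3m_3)z^2+(2m_2+3m_3)z+m_2+m_3 .$$
This forces $z<1$, because $m_3<m_1$. The order $2,1,3$ is symmetric.

By (F3), we can therefore choose $0<\rho\le2\cdot10^{-8}m_1m_2$ and points $c_\pm$ on $\gamma_\pm$ at which
$$|x|=\rho,\qquad|q_3-\tfrac12(q_1+q_2)|<2\rho .$$
Put $\ell_0=\sqrt{2m_1m_2\mu\rho}$. Since $1+2U\ge2m_1m_2/|x|$, each ray has length at least $2\ell_0$ between $0$ and $c_\pm$. It therefore suffices to join $c_-$ to $c_+$ by paths of length less than $3.9\,\ell_0$.

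We will use that, for $|x|\le\rho$,
$$1+2U\le\frac{2m_1m_2}{|x|}\Big(1+10^{-8}+\frac{\delta|x|}{r_{13}}+\frac{\delta|x|}{r_{23}}\Big).\tag{5.1}$$

**The end pieces.** Starting from $c_\pm$, keep $x$ fixed and move body 3 to the midpoint of the other two. Use a collision-free path made of two segments, of total length at most $2\rho$.

In units of $\rho$, the integral of $r_{i3}^{-1/2}$ along each segment is at most $4$. By (5.1), each end piece has Jacobi length at most
$$\varepsilon\ell_0(2.001+16\sqrt\delta)<0.031\,\ell_0 .$$

**The heavy pair.** Let $e(s)$, $0\le s\le2N$, be a shortest constant-speed arc in $S^{d-1}$ between the directions of $x$ at $c_-$ and $c_+$. Put
$$\Theta=\sqrt{\pi^2+(2N\varepsilon)^2},\qquad\vartheta=\frac{\Theta(s-N)}{2N},\qquad r=\frac{\cos^2(\Theta/4)}{\cos^2(\vartheta/2)},\qquad x(s)=\rho\,r\,e(s).$$
We have $2N\varepsilon\le\pi\varepsilon/\theta+10\varepsilon<3.29$. Hence $\Theta<4.55$, $\ \sin(\Theta/4)<0.91$ and $\tan(\Theta/4)<2.2$. Note that $r\le1$, with equality at both ends.

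The measure
$$d\mathfrak m=r^{-1/2}\sqrt{dr^2+r^2d\vartheta^2}=\cos(\Theta/4)\sec^2(\vartheta/2)\,d\vartheta$$
has total mass $4\sin(\Theta/4)<3.64$. Since $N>111$, its density varies by a factor of at most $e^{2.2\Theta/N}<1.1$ on any $s$-interval of length $2$.

**The light body.** Let $\zeta_0=(1,1)/\sqrt2\in S^{2d-3}\subset\mathbb F^2$. Let $S^{2d-4}$ be the equator orthogonal to $\zeta_0$ for the real inner product. For $\zeta=(\zeta_1,\dots,\zeta_N)\in(S^{2d-4})^N$ put
$$(\alpha,\beta)(\tau)=\zeta_0\cos\tau+\zeta_i\sin\tau\quad\text{on }[(i-1)\pi,i\pi],\qquad\lambda=|\alpha|^2 .$$

On each of these intervals $\lambda$ has the form $a+b\cos(2\tau+\tau_0)$ and takes values in $[0,1]$. So $\int|d\lambda|\le2$, and $\lambda\in\{0,1\}$ only finitely often.

Moreover $\lambda=\sin^2\psi$, where $\psi\in[0,\pi/2]$ is 1-Lipschitz and equals $\pi/4$ at both ends of the interval. Hence, on each interval,
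$$\int\frac{|d\lambda|}{\sqrt{\lambda(1-\lambda)}}\le2\pi,\qquad\int\lambda(1-\lambda)\,d\tau\ge\frac\pi{16}.$$

Define $s=s_\zeta(\tau)$ by $s(0)=0$ and
$$ds=|d\lambda|+c_i\lambda(1-\lambda)\,d\tau .$$
The constant $c_i\in[0,32/\pi]$ is chosen so that $s$ increases by exactly $2$ on the $i$-th interval. It depends continuously on $\zeta_i$. The middle piece of our path is
$$q_2-q_1=x(s),\qquad q_3=q_1+\lambda\,x(s).$$

Here $X=(\lambda-\lambda_0)x$, $\ |d\lambda|\le ds$ and $|de|^2+\varepsilon^2ds^2\le d\vartheta^2$. Therefore
$$\|dq\|\le(1+\varepsilon)\sqrt\mu\,\rho\sqrt{dr^2+r^2d\vartheta^2}.$$
For the potential, use $\sqrt{1+y}-1\le\min(\sqrt y,y/2)$. On each interval this gives
$$\int\Big(\sqrt{1+\tfrac{\delta}{\lambda(1-\lambda)}}-1\Big)ds\le2\pi\sqrt\delta+16\delta<0.065 .$$
The $\mathfrak m$-average of the square root of the bracket in (5.1) is thus at most $1+10^{-8}+1.1\cdot0.0325<1.036$.

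The middle piece therefore has length at most $1.015\cdot1.036\cdot3.64\,\ell_0<3.83\,\ell_0$. With the two end pieces, the total is less than $3.9\,\ell_0$.

**The lift and its homology class.** Choose smooth $h(s),h^*(s)\in\mathbb F^2$ with $\sigma(h)=x(s)=-\sigma(h^*)$. Define
$$j_s:S^{2d-3}\to M,\qquad j_s(\alpha,\beta)=(\beta h^*,\alpha h^*,h).$$
The middle piece lifts to $\tau\mapsto j_{s_\zeta(\tau)}((\alpha,\beta)(\tau))$, whose endpoints do not depend on $\zeta$. Attach fixed lifts of the remaining pieces. After applying an element of $G$, the paths end at $u_+$.

The set of pairs $(h,h^*)$ with $\sigma(h)=-\sigma(h^*)\ne0$ is connected. For $h=(0,1)$ and $h^*=(1,0)$, the formula for $j_s$ gives the fibre inclusion $j$ of (2.1). So every $j_s$ is homotopic to $j$.

We have $H_*(\Omega S^{2d-3};\mathbb Q)=\mathbb Q[\iota]$, where $\iota$ is represented by the family of half great circles [BS]. Deform $s_\zeta$ so that $(\alpha,\beta)$ moves first and $s$ moves afterwards. This shows that our family represents $\pm(\Omega j)_*\iota^N$ in the space of paths with both ends fixed.

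This class is nonzero. Indeed, the loop spaces of the base and of the fibre of (2.1) have homology only in even degrees. So the Serre spectral sequence of the looped fibration degenerates, and $(\Omega j)_*$ is injective.

Finally, the inclusion $O\to M$ is null-homotopic. To see this, move the base point of the orbit to a point with $u_3=0$. The orbit map then factors through $G_1\times G_2$, which has dimension $2d-4$, and $M$ is $(2d-4)$-connected. Hence $\mathcal P\simeq O\times\Omega M$, and the class remains nonzero in $\mathcal P$. ∎

## 6. Solutions of large index

**Proposition 6.1.** *There is $r_0>0$ such that, for all large $R$, there is a collision-free solution on a compact interval with the following properties. Its endpoints are within distance $1$ of $z_\pm$. The minimum of $\|q\|$ is interior and at least $r_0/2$. Moreover $\operatorname{ind}q\ge D-1$.*

*Proof.* Choose $r_0$, independent of $R$, so that $\phi(0,z)<\ell_0/20$ for $\|z\|\le r_0$, and so that the paths of §5 avoid this ball. Choose $r_1>R+A_R$. The compact set $\mathcal D=\Pi^{-1}\{r_0\le\|q\|\le r_1\}$ contains those paths.

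**Step 1: Riemannian approximation.** Let $K_0$ be the cometric of a $G$-invariant cylindrical metric on $M\cong\mathbb R\times V$. Let $\chi:M\to[0,1]$ be smooth, invariant and compactly supported, with $\chi=1$ near $\mathcal D$. For $\eta,\Lambda>0$, the cometric
$$\chi K+(\eta+1-\chi)K_0+\Lambda|J|^2$$
defines a complete $G$-invariant Riemannian metric on $M$.

Fix $\eta$ and let $\Lambda\to\infty$. The squared norm of a vector $Y$ over $\mathcal D$ decreases to
$$\sup_{J(p)=0}\big(2p(Y)-K(p)-\eta K_0(p)\big).$$
At collision-free points this is at most $(1+2U)\|\Pi_*Y\|^2$. By monotone convergence and compactness of the family, for large $\Lambda$ all the paths of §5 have length less than $A_R$.

By Sard's theorem, we can move $u_+$ by an amount tending to $0$ with $\eta$ so that it is not a focal point of $O$. We do this keeping the strict length bound.

Morse theory and Proposition 5.1 now give a geodesic from $O$ to this point which is normal to $O$, has length $\ell_\eta<A_R$, and has index $D$. Normality means that $J=0$ initially, and hence throughout. On $J^{-1}(0)$ the term $\Lambda|J|^2$ does not affect the Hamiltonian flow.

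**Step 2: the limit $\eta\to0$.** Parametrize these geodesics by arclength. Their initial and final covectors are bounded, because $K$ is positive definite on $J^{-1}(0)$ over neighbourhoods of $z_\pm$. Pass to a subsequence along which these covectors and the lengths converge. Write $p_\eta\to p$ for the initial covectors, and $\ell_\eta\to\ell$.

Suppose that infinitely many of the geodesics meet $\partial\mathcal D$. Consider the arcs before the first meeting and after the last one. By Lemma 2.1 and continuous dependence, a subsequence of these arcs converges to regularized solutions. So there are $z,z'$ with norms in $\{r_0,r_1\}$ such that
$$\phi(z_-,z)+\phi(z',z_+)\le A_R .$$
The norm $r_1$ is impossible, because $\phi$ dominates the distance of the mass norm. If both norms equal $r_0$, the triangle inequality contradicts the choice of $r_0$.

So the geodesics stay in $\mathcal D$. They converge to a regularized solution from $z_-$ to $z_+$ with $\|q\|\ge r_0$.

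**Step 3: persistence of the index.** Let $\eta\ge0$ be small and let $p'\in J^{-1}(0)$ be close to $p$. Let $\Phi_s$ be the flow of $\frac12(K+\eta K_0+|J|^2)$. Let $\mathcal L'$ be the conormal bundle of the $G$-orbit through the base point of $p'$.

Call $s$ *focal* if $d\Phi_s(T_{p'}\mathcal L')$ meets the vertical subspace nontrivially. Since $\mathcal L'\subset J^{-1}(0)$, this path of Lagrangian subspaces does not depend on the coefficient of $|J|^2$.

The Hamiltonian is positive definite over collision-free configurations, even when $\eta=0$. So there is $s_*>0$ such that $(0,s_*]$ contains no focal time for any nearby parameters. In particular $\ell\ge s_*$. For the same reason, focal times of $(0,p)$ near $\ell$ are isolated. Choose a nonfocal $\ell'>\ell$ close to $\ell$.

The Maslov index of the path on $[s_*,\ell']$ is constant for $(\eta,p')$ near $(0,p)$. Whenever the Hamiltonian is positive definite along the orbit, this index counts the focal times with multiplicity [Du]. For $(\eta,p_\eta)$ the count is at least $D$, by the Morse index theorem.

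The sets $C_j$ have codimension $d>1$. So there are $p'\in\widetilde{\mathcal N}$ arbitrarily close to $p$ whose orbits for $\eta=0$ are collision-free on $[0,\ell']$. Such an orbit has at least $D$ focal times.

Over collision-free configurations, $\Pi$ is a Riemannian submersion from the metric of $K+|J|^2$ to the Jacobi metric. Focal points of a fibre along a horizontal geodesic are the conjugate points of its projection, with the same multiplicities. The projection $q$ is therefore a Jacobi geodesic of index at least $D$.

The assertions about the endpoints and the minimum hold when $p'$ and $\ell'$ are close enough to $p$ and $\ell$. Here we use $\|z_-\|=\|z_+\|$ and the strict convexity of $\|q\|^2$.

**Step 4: fixing the time.** Take a $D$-dimensional space of smooth variations on which the second variation of Jacobi length is negative definite. For small $\xi$ in this space, parametrize $q+\xi$ with speed $\sqrt{1+2U}$, and let $\mathcal T(\xi)$ be its duration. Its action $\int(\frac12\|\dot q\|^2+U+\frac12)\,dt$ then equals its Jacobi length.

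Rescale time linearly to the duration $\mathcal T(0)$. This multiplies the action by $\frac12(c+c^{-1})$, where $c=\mathcal T(\xi)/\mathcal T(0)$. On $\ker d\mathcal T(0)$ this factor is $1+O(|\xi|^4)$. Hence the fixed-time action has index at least $D-1$. ∎

## 7. Proof of Theorem A for $d=3,5$

Apply Proposition 6.1 along a sequence $R\to\infty$. Translate time so that each resulting solution $q^n$ has minimal norm at $t=0$. By (4.1) and Proposition 4.2, both entry radii are bounded by some $R_*\ge1$.

Lemma 4.1(a) applies at both ends. The states at $t=R_*$ lie in a compact set of collision-free states, so a subsequence of them converges. On each bounded time interval the $q^n$ stay in a compact subset of $E\setminus\{0\}$, by convexity of $\|q^n\|^2$ and the bound $\|q^n\|\ge r_0/2$.

By Lemma 2.1 and continuous dependence, the subsequence converges to a regularized solution $q$ defined for all $t$. By Lemma 4.1(a),
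$$\|\dot q(t)-a_\pm\|\le C/|t|\qquad\text{for }\pm t\ge R_* .$$
For these times $q$ lies in the cones $\mathcal C(b_\pm)$. Collisions are isolated, so there are only finitely many. ∎

## 8. Proof of Theorem B

Let $\mathcal N^\pm\subset\mathcal N$ be the open sets of states whose regularized motion is hyperbolic in the future or in the past. By (F2), the asymptotic velocities $a^\pm:\mathcal N^\pm\to S^\circ$ are analytic. Fix $a_-$ and let $\mathcal B=(a^-)^{-1}(a_-)$ be its beam.

**The beam is Lagrangian.** In the far past $\|\nabla^2U(q(t))\|\le C|t|^{-3}$, locally uniformly in the initial state. Hence the differential of $a^-$ sends a Jacobi field $\xi$ to $\lim_{t\to-\infty}\dot\xi$.

Fields in its kernel satisfy $\dot\xi=O(|t|^{-1})$ and $\xi=O(\log|t|)$. Their symplectic products, which are constant in time, therefore vanish. The kernel is thus isotropic, and its dimension is at least $(4d-1)-(2d-1)=2d$. So $a^-$ is a submersion, and $\mathcal B$ is an invariant analytic Lagrangian submanifold of dimension $2d$.

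**Lemma 8.1.** *The analytic set $\mathcal B\cap C_j$ has dimension at most $2d-2$.*

*Proof.* Suppose it contains a submanifold $\Sigma$ of dimension $2d-1$. We show that $\mathcal B$ then contains a whole sphere of collision states, and that this is topologically impossible.

The flow-out of $\Sigma$ is open in $\mathcal B$. Angular momentum cannot vanish on an open subset of $\mathcal B$. If it did, all infinitesimal rotations would be tangent to this Lagrangian submanifold, and so would fix $a_-\ne0$.

On $C_j$ the angular momentum is $X\wedge P$. Choose a point of $\Sigma$ with $X\wedge P\ne0$, and let
$$\mathcal S=\{(X,P)\}\times S^{d-1}\subset C_j .$$

Each tangent space of $\Sigma$ is isotropic for $dP\wedge dX$. Its projection to the $(X,P)$ variables therefore has dimension at most $d$, so it contains all $d-1$ directions of $\omega$. Hence the interior $\mathcal O$ of $\mathcal S\cap\mathcal B$ in $\mathcal S$ is nonempty.

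Each solution through $\mathcal S$ lies in $\operatorname{span}(X,P,\omega)$ and has nonzero angular momentum. By (F3) it exists for all time.

Let $\omega_n\in\mathcal O$ converge to $\omega$. Apply Lemma 4.1 to the time-reversed solutions, with $b=-a_-$ and with $T_n$ sufficiently large. Their minimal norms are bounded, and by (2.3) so are the times at which the minima occur. Alternative (b) is therefore impossible for every subsequence. Alternative (a) then shows that $(X,P,\omega)\in\mathcal B$.

Since $a^-$ is analytic near this point and constant on $\mathcal O$, we get $\omega\in\mathcal O$. So $\mathcal O$ is open and closed, and $\mathcal S\subset\mathcal B$.

Now consider the principal $G_j$-bundle over $\mathcal N$ obtained by dividing $\widetilde{\mathcal N}$ by the other two factors of $G$. The flow lifts to this bundle. Over $\mathcal S$ it is the Hopf bundle $\{|p_u|=\text{const}\}\to S^{d-1}$, which is nontrivial. Over collision-free states it is the pullback of the Hopf bundle by $x_j/|x_j|$.

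Flow the compact set $\mathcal S\subset\mathcal B$ far into the past. By (F2), $x_j/|x_j|$ is then uniformly close to a single direction. So the bundle is trivial over the image of $\mathcal S$, and hence over $\mathcal S$. This is a contradiction. ∎

**Conclusion for $d=3,5$.** By Theorem A, the analytic map $a^+:\mathcal B\cap\mathcal N^+\to S^\circ$ is onto. It is constant along orbits.

By Lemma 8.1, its values on colliding orbits lie in a countable union of smooth images of manifolds of dimension at most $2d-2$. They form a null set, since $\dim S=2d-1$. Its critical values also form a null set, by Sard's theorem.

Almost every $a_+$ is therefore a regular value attained by a collision-free orbit. Collision-free bi-hyperbolic motions form an open set, so every such $a_+$ is an interior point of $\mathcal I(a_-)$. ∎

**The other dimensions.** Let $d\ge4$. A regularized solution stays in the span of its positions and velocities at one collision-free time. This span has dimension at most $4$ and contains the components of $a_\pm$.

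The components of any given pair $a_\pm$ also span at most four dimensions. Isometric embeddings therefore carry data and solutions between $\mathbb R^d$ and $\mathbb R^5$. This proves Theorem A in $\mathbb R^d$.

For Theorem B, let $Y$ be the span of the components of $a_-$, so that $\dim Y\le2$. Record the projections to $Y$ of the two Jacobi vectors of $a_+$, together with the Gram matrix of their projections to $Y^\perp$. By the same isometry argument, whether $a_+\in\mathcal I(a_-)$ depends only on these data, and not on $d\ge4$.

The Gram matrix is positive definite on an open subset of $S$ of full measure. There the data define a surjective submersion onto a manifold that does not depend on $d$. Such a map is open, and a set is null exactly when its preimage is null. Theorem B for $d=5$ therefore implies Theorem B for every $d\ge4$. ∎
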